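# The least Hilbert function of a Gorenstein algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over any field, the Hilbert functions of graded Artinian Gorenstein algebras of given codimension and socle degree have an entrywise least element, and we compute it. This determines Stanley's function $f(r)$ for every $r$ and classifies the Gorenstein $h$-vectors of socle degrees four and five. The proof adapts the method of flat bilinear forms from submanifold theory. In return, we obtain the sharp nullity estimate for flat symmetric bilinear forms in every signature.

## 1. Introduction

A *Gorenstein algebra* will mean a standard graded Artinian Gorenstein algebra $A=A_0\oplus\dots\oplus A_e$ over a field $\Bbbk$. Its $h$-vector has entries $h_i=\dim A_i=h_{e-i}$. We call $r=h_1$ the codimension and $e$ the socle degree. Let $f_{e,i}(r)$ be the least possible value of $h_i$. There is nothing to determine for $e\le3$.

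### Previous results

Stanley [St1] found the nonunimodal Gorenstein $h$-vector $(1,13,12,13,1)$. He introduced $f(r)=f_{4,2}(r)$ and conjectured that $f(r)\sim(6r)^{2/3}$ [St2]. The best results known to us are the following.

* Migliore, Nagel and Zanello [MNZ1, MNZ2] proved this conjecture and found the asymptotics of every $f_{e,i}$. Their lower bounds are exact in some families, but not in general.
* Zanello [Za] reduced the classification in socle degree four to the determination of $f(r)$.
* Migliore and Zanello [MZ] classified the $h$-vectors with $e=4$, $r\le17$ and with $e=5$, $r\le25$. Ahn, Migliore and Shin [AMS] excluded $(1,19,17,19,1)$.
* In characteristic zero, Bezerra, Gondim, Ilardi and Zappalà [BGIZ] found $f(r)$ for $24\le r\le27$ and $r=40$, leaving $r=21,22,23$ open. They noted that it is unknown whether a least $h$-vector exists for given $r$ and $e$.
* The *full Perazzo conjecture* of [BGIZ] says that a specific $h$-vector of codimension $m+\binom{m+e-2}{e-1}$ is minimal. They proved it for $m=3$, for $e=4$, $m\le5$, and for $e=5$, $m\le10$. A general proof of this minimality statement is announced in the preprint [Ca], which we do not use.

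### New results

Order the monomials in $y_1,y_2,\dots$ colexicographically: $Y<Y'$ if $Y$ has the smaller exponent at the largest index where the exponents differ. Fix $e\ge4$ and list the monomials of degree at most $e-1$ in increasing order:
$$M_1,M_2,\ldots\;=\;1,\ y_1,\ \dots,\ y_1^{e-1},\ y_2,\ y_2y_1,\ \dots,\ y_2y_1^{e-2},\ y_2^2,\ \dots$$
Let $b_j(w)$ be the number of monomials of degree at most $j$ among $M_1,\dots,M_w$. Given $r\geq 1$, call $w\ge0$ *admissible* if $w+b_1(w)\le r$. For such $w$ define $H^w_0=H^w_e=1$ and
$$H^w_i=b_i(w)+b_{e-i}(w)+r-w-b_1(w),\qquad 1\le i\le e-1 .$$
Note that $H^w_1=r$.

Let $W$ be the largest admissible integer. If $W=0$, put $w^*=0$. Otherwise let $t$ be the degree of $M_W$ and $a$ its degree in the variables $y_2,y_3,\dots$, and put
$$w^*=\begin{cases}W&\text{if }a+t>e,\\ W-(t-a+1)&\text{if }a+t\le e.\end{cases}$$

**Theorem 1.** *Let $\Bbbk$ be any field, $e\ge4$ and $r\ge1$. Then $H^{w^*}$ is a Gorenstein $h$-vector, and every Gorenstein $h$-vector of codimension $r$ and socle degree $e$ satisfies $h_i\ge H^{w^*}_i$ for all $i$. In particular,*
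$$f_{e,i}(r)=H^{w^*}_i=\min_{w\text{ admissible}}H^w_i .$$

For an integer $t\ge0$ write $t=\binom{m+1}2+k$ with $0\le k\le m$, and set
$$\Delta(t)=\binom m3+\binom{k-1}2,$$
where the last term is $0$ if $k=0$.

**Theorem 2.** *Let $\Bbbk$ be infinite and $r,h\ge1$.*

(a) *$(1,r,h,r,1)$ is a Gorenstein $h$-vector if and only if $h\le\binom{r+1}2$ and $r\le h+\Delta(\lfloor h/2\rfloor)$.*

(b) *$(1,r,h,h,r,1)$ is a Gorenstein $h$-vector if and only if $H_2^{w^*}\le h\le\binom{r+1}2$, where $H^{w^*}$ is computed for $e=5$.*

For example, the least codimension in which $h_2=r-\delta$ occurs is as follows.

| $\delta$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|---|---|---|
| $e=4$ | 13 | 20 | 23 | 24 | 31 | 34 | 35 | 38 | 39 | 40 |
| $e=5$ | 17 | 18 | 28 | 29 | 34 | 35 | 37 | 38 | 39 | 49 |

For $(r,e)=(125,8)$ the least $h$-vector is $(1,125,95,77,71,77,95,125,1)$. So the value $h_4=70$, left open in the introduction of [MNZ2], does not occur.

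We also obtain the full Perazzo conjecture in a stronger form, with "least" in place of "minimal" and in every characteristic.

**Corollary 3.** *If $m\ge2$ and $r=m+\binom{m+e-2}{e-1}$, the least Gorenstein $h$-vector is the full Perazzo vector*
$$h_i=\binom{m+i-1}{i}+\binom{m+e-i-1}{e-i},\qquad1\le i\le e-1.$$

Section 7 gives two applications to submanifold theory.

### Method

A bilinear map $\varphi$ into an inner product space is *flat* if
$$\langle\varphi(x,y),\varphi(z,t)\rangle=\langle\varphi(x,t),\varphi(z,y)\rangle .$$
In their work on Kaehler submanifolds, Chion and Dajczer [CD] estimate nullities of flat forms by a method that goes back to Moore [Mo]. The kernel of a regular element produces an isotropic subspace, and an isotropic subspace occupies at most half of a nondegenerate space.

In a Gorenstein algebra, commutativity makes multiplication flat with respect to the duality pairing. We apply the method to the kernels of two regular elements at once. This gives a rank bound twice as large as the one supplied by Green's restriction theorem (Proposition 6), and the doubled bound is sharp. The extremal examples are Stanley's trivial extensions with powers of new variables added, as in [MNZ1, MNZ2]. What is new is that nothing else does better.

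## 2. Preliminaries

Extension of scalars preserves $h$-vectors and the Gorenstein property. For the lower bound in Sections 2–5 we therefore take $\Bbbk$ algebraically closed.

**Duality.** If $C$ is Gorenstein of socle degree $n$, fix an isomorphism $\int\colon C_n\to\Bbbk$. The pairings $C_j\times C_{n-j}\to\Bbbk$ given by $\int xy$ are perfect. If $0\ne P\in C_s$, then $C/(0:P)$ is Gorenstein of socle degree $n-s$, with degree $j$ part isomorphic to $PC_j$. In particular,
$$\dim PC_j=\dim PC_{n-s-j}.\tag{1}$$

**Shadows.** We recall standard facts from [BH, §4.2] and [BG]. Let $L_\mu(N)$ be the set of the first $N$ monomials of degree $\mu$. For $j\le\mu$, the degree $j$ divisors of its members form an initial segment $L_j(\partial_{\mu,j}N)$. The functions $\partial_{\mu,j}$ are nondecreasing and satisfy $\partial_{j,i}\partial_{\mu,j}=\partial_{\mu,i}$. If $N=\sum_t\binom{a_t}t$ is the $\mu$-th Macaulay expansion, then $\partial_{\mu,\mu-1}N=\sum_t\binom{a_t-1}{t-1}$.

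Green's theorem ([Gr], [BH, Theorem 4.2.12]) holds over every infinite field. It says that if $Q$ is a standard graded algebra with $\dim Q_\mu=N$, then $\dim(Q/\ell Q)_\mu\le\sum_t\binom{a_t-1}t$ for general $\ell\in Q_1$. By Pascal's rule, this means
$$\dim\ell Q_{\mu-1}\ge\partial_{\mu,\mu-1}N.\tag{2}$$

**Lemma 4.** *Let $Q$ be standard graded and $1\le j\le\mu$. A product $R$ of $\mu-j$ general linear forms satisfies*
$$\dim Q_j\ge\dim RQ_j\ge\partial_{\mu,j}(\dim Q_\mu).$$

*Proof.* By semicontinuity it suffices to find one such product. The case $j=\mu$ is trivial. Otherwise choose $\ell$ as in (2) and apply induction to $Q/(0:\ell)$, whose degree $\mu-1$ part is isomorphic to $\ell Q_{\mu-1}$. ∎

**Regular elements.** Let $\varphi\colon V_1\times V_2\to E$ be a bilinear map of finite-dimensional spaces over an infinite field. Call $u\in V_1$ *regular* if $\varphi_u=\varphi(u,\cdot)$ has the largest rank. The next lemma is Moore's [Mo], and is the basic tool of [CD].

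**Lemma 5.** *If $u$ is regular, then $\varphi(V_1,\ker\varphi_u)\subset\operatorname{im}\varphi_u$.*

*Proof.* Let $\varphi(u,z_1),\dots,\varphi(u,z_n)$ be a basis of the image. Suppose that $x\in\ker\varphi_u$ and that $\varphi(v,x)$ lies outside the image. For all but finitely many $\lambda$, the vectors $\varphi(u+\lambda v,z_i)$ and $\varphi(v,x)$ are independent. Since $\varphi(u+\lambda v,x)=\lambda\varphi(v,x)$, some $\varphi_{u+\lambda v}$ has rank greater than $n$, a contradiction. ∎

## 3. The isotropy estimate

Let $C$ be Gorenstein of socle degree $\mu+1$, with $\mu\ge3$. Let $\mathcal R\subset C_1$ be the dense open set of regular elements of the multiplication $C_1\times C_1\to C_2$. For $u\in\mathcal R$ put
$$K(u)=\{x\in C_1: ux=0\}.$$
These spaces form a vector bundle over $\mathcal R$, of some rank $N$. Let $\sigma$ be the largest value of $\dim RC_1$, where $R$ is a product of $\mu-1$ linear forms.

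**Proposition 6.** *Suppose $N>0$, and put $d=\partial_{\mu,1}N$. There is $\eta\in\{0,2\}$ such that*
$$\sigma\ge2d+2-\eta\qquad\text{and}\qquad\dim(C/uC)_j\ge\partial_{\mu,j}N+\eta$$
*for all $u\in\mathcal R$ and $1\le j<\mu$.*

*Proof.* Lemma 5 gives $K(u)C_1\subset uC_1$. Hence $K(u)^2C_1\subset uK(u)C_1=0$. Since $C$ has no socle in degree two,
$$K(u)^2=0.\tag{3}$$

The space $K(u)$ is the orthogonal complement of $uC_{\mu-1}$, so it is dual to $(C/uC)_\mu$. Thus $\dim(C/uC)_\mu=N$. Moreover, for $R\in C_{\mu-1}$,
$$\dim RK(u)=\dim R\,(C/uC)_1,\tag{4}$$
because both sides equal the rank of the pairing $\int Rxy$ on $K(u)\times C_1$.

Take $u,v\in\mathcal R$ and a product $P$ of $\mu-2$ linear forms. On $C_1$ consider the symmetric bilinear form
$$\langle x,y\rangle=\int(u+v)P\,xy .$$
Its rank is at most $\sigma$, and its radical is the kernel of multiplication by $(u+v)P$.

The subspace $T=K(u)+K(v)$ is totally isotropic. Indeed, each summand is totally isotropic by (3), and $(u+v)xy=0$ for $x\in K(u)$, $y\in K(v)$. The image of $T$ modulo the radical therefore has dimension at most $\sigma/2$. This says that
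$$\sigma\ge2\dim\big((u+v)PT\big)=2\dim\big(vPK(u)+uPK(v)\big).\tag{5}$$

By (4) and Lemma 4, the condition
$$\dim vPK(u)\ge d\tag{6}$$
holds on a nonempty open subset of the irreducible variety $\mathcal R\times\mathcal R\times C_1^{\mu-2}$ that parametrizes $u$, $v$ and the factors of $P$. In particular, $\sigma\ge2d$.

*Case 1: $\ell^2K(v)\ne0$ for some $\ell\in C_1$ and $v\in\mathcal R$.* For this $v$ and general $u$, the space $u^2K(v)\subset C_3$ is nonzero. Products of linear forms span $C_{\mu-2}$, so by duality $u^2PK(v)\ne0$ for some $P$. This is a second nonempty open condition on the same variety, and we impose it together with (6).

Multiplication by $u$ then kills $vPK(u)$ but not $uPK(v)$. The sum in (5) has dimension at least $d+1$, so $\sigma\ge2d+2$. Together with Lemma 4 for $C/uC$, this proves the proposition with $\eta=0$.

*Case 2: $\ell^2K(v)=0$ for all $\ell\in C_1$ and $v\in\mathcal R$.* (This requires characteristic two, since otherwise squares span $C_2$.) Fix $u\in\mathcal R$ and let
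$$Q=C/(u,\ \ell^2:\ell\in C_1).$$
The degree $\mu$ part of this ideal still has orthogonal complement $K(u)$, so $\dim Q_\mu=N$.

Choose general $\ell_1,\dots,\ell_\mu\in Q_1$. Their product is nonzero and their squares vanish. The $\binom\mu j$ squarefree monomials of degree $j$ in them are therefore independent, as one sees by multiplying a relation by complementary monomials. The product $R=\ell_1\cdots\ell_{\mu-j}$ kills all but one of these monomials. By Lemma 4, for $1\le j<\mu$,
$$\dim(C/uC)_j\ge\dim Q_j\ge\dim RQ_j+\binom\mu j-1\ge\partial_{\mu,j}N+2 .$$
Since $\sigma\ge2d$, the proposition holds with $\eta=2$. ∎

## 4. Ranks of generic products

Let $A$ be Gorenstein of codimension $r$ and socle degree $e\ge4$. For $0\le s\le e$, let $\rho(s,j)$ be the largest value of $\dim PA_j$, where $P$ is a product of $s$ linear forms. Thus $\rho(0,j)=h_j$.

There is a dense open set of $e$-tuples of linear forms all of whose subproducts attain these largest values for all $j$. Call a tuple *generic* if it is an initial part of such an $e$-tuple. A generic tuple of length less than $e$ stays generic when a general linear form is appended.

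Let $(\ell_1,\dots,\ell_s,u)$ be generic and $P=\ell_1\cdots\ell_s$. The algebra
$$Q(P,u)=A/\big((0:P)+uA\big)$$
has degree $j$ part isomorphic to $PA_j/uPA_{j-1}$, of dimension
$$q(s,j):=\rho(s,j)-\rho(s+1,j-1).$$
For $2\le j\le e-1$ put
$$c_j:=q(e-1-j,\,j)=\rho(e-1-j,1)-\rho(e-j,1),\tag{7}$$
where the second equality follows from (1).

**Lemma 7.** *We have $q(s,j)\ge q(s+1,j)$ for $s\le e-2$, and $c_j\ge\partial_{n,j}\,c_n$ for $2\le j\le n\le e-1$.*

*Proof.* Append a general $v$ to the tuple above. Then $Q(Pv,u)$ has Hilbert function $q(s+1,\cdot)$ and is a quotient of $Q(P,u)$. This proves the first claim.

Since $v\,(0:Pv)\subset(0:P)$, multiplication by $v$ induces a surjection
$$Q(Pv,u)_{n-1}\longrightarrow v\,Q(P,u)_{n-1}.$$
Take $s=e-1-n$ with $n\ge3$. Then (2), applied to $Q(P,u)$, gives $c_{n-1}\ge\partial_{n,n-1}c_n$. Iterating proves the second claim. ∎

## 5. The lower bound

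Let $\gamma_j(w)$ be the number of monomials of degree exactly $j$ among $M_1,\dots,M_w$. For $2\le i\le e/2$ put
$$\delta_i(w)=w+b_1(w)-b_i(w)-b_{e-i}(w)=\sum_{j=e-i+1}^{e-1}\gamma_j(w)-\sum_{j=2}^i\gamma_j(w).\tag{8}$$
Then $H^w_i=r-\delta_i(w)$.

**Proposition 8.** *For each $2\le i\le e/2$ there is an admissible $w$ with $h_i\ge H^w_i$.*

*Proof.* Put $\mu=e-i+1$, so that $i<\mu\le e-1$, and let $S=\sum_{j=\mu}^{e-1}c_j$. The definitions give three telescoping sums:
$$\sum_{j=2}^{e-1}c_j=r-\rho(e-2,1),\qquad S=r-\rho(i-1,1),\qquad\sum_{j=2}^iq(i-j,j)=h_i-\rho(i-1,1).$$
Hence
$$r=\rho(e-2,1)+\sum_{j=2}^{\mu-1}c_j+S,\qquad r-h_i=S-\sum_{j=2}^iq(i-j,j).\tag{9}$$

If $c_\mu=0$, then $S=0$ by Lemma 7, so $h_i\ge r=H^0_i$. Assume now that $N=c_\mu>0$, and put $g_j=\partial_{\mu,j}N$ for $0\le j<\mu$. All $g_j$ are positive, and $g_0=1$.

*Step 1: applying the isotropy estimate.* Take a generic tuple $(\ell_1,\dots,\ell_{i-2},u)$ and let
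$$C=A/(0:\ell_1\cdots\ell_{i-2}).$$
This algebra is Gorenstein of socle degree $\mu+1$. The element $u$ is regular for $C$, and $\dim K(u)=N$ by (7). The quotient $C/uC$ has Hilbert function $q(i-2,\cdot)$. Also $\sigma\le\rho(e-2,1)$, because $(i-2)+(\mu-1)=e-2$.

Proposition 6 and Lemma 7 give $\eta\in\{0,2\}$ such that
$$\begin{aligned}
\rho(e-2,1)&\ge2(g_0+g_1)-\eta,\\
q(i-j,j)&\ge q(i-2,j)\ge g_j+\eta&&(2\le j\le i),\\
c_j&\ge g_j&&(2\le j<\mu).
\end{aligned}$$
Set
$$w=\sum_{j=0}^{\mu-1}g_j+S-\eta\ \ge0 .$$
Substituting in (9), we get
$$r\ge w+g_0+g_1,\qquad r-h_i\le S-\eta-\sum_{j=2}^ig_j.\tag{10}$$

*Step 2: $\gamma_j(w)\le g_j$ for $j<\mu$.* Encode a monomial $Y$ by the indices of its factors in weakly decreasing order, followed by zeros. The colexicographic order becomes the lexicographic order of these lists. Let $Y^\sharp$ be the monomial of degree $\mu$ obtained by changing the zeros to ones and keeping the first $\mu$ entries. Then $Y\le Z$ implies $Y^\sharp\le Z^\sharp$. Therefore
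$$\Omega=\{Y:\deg Y\le e-1,\ Y^\sharp\in L_\mu(N)\}$$
is an initial segment of $M_1,M_2,\dots$.

If $\deg Y=j<\mu$, then $Y^\sharp=Yy_1^{\mu-j}$ is the least multiple of $Y$ of degree $\mu$. So $Y\in\Omega$ exactly when $Y$ divides a member of $L_\mu(N)$. Thus $\Omega$ has exactly $g_j$ members of degree $j$.

If $\deg Y=j\ge\mu$, then $Y^\sharp$ divides $Y$. Since $\partial_{j,\mu}c_j\le N$ by Lemma 7, it follows that $L_j(c_j)\subset\Omega$.

Hence $|\Omega|\ge\sum_{j<\mu}g_j+S\ge w$. So $M_1,\dots,M_w\in\Omega$, which proves Step 2.

*Step 3: conclusion.* By Step 2 and (10), we have $w+b_1(w)\le w+g_0+g_1\le r$, so $w$ is admissible. Moreover,
$$\delta_i(w)=w-\sum_{j<\mu}\gamma_j(w)-\sum_{j=2}^i\gamma_j(w)\ \ge\ S-\eta-\sum_{j=2}^ig_j\ \ge\ r-h_i .$$
This says that $h_i\ge H_i^w$. ∎

## 6. Proofs of the main results

**Lemma 9.** *For admissible $w$, the vector $H^w$ is a Gorenstein $h$-vector over every field.*

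*Proof.* We use inverse systems with the contraction action [IK]. A nonzero form $F$ of degree $e$ defines a Gorenstein algebra in which $h_i$ is the dimension of the space of degree $i$ contractions of $F$.

Put $\widetilde M_s=y_0^{\,e-1-\deg M_s}M_s$. The set $\{M_1,\dots,M_w\}$ is closed under taking divisors. Hence $\widetilde M_1,\dots,\widetilde M_w$ have exactly $b_j(w)$ divisors of degree $j$, for $0\le j\le e-1$. Let $\varepsilon=r-w-b_1(w)$ and, with new variables $x_s$ and $z_k$, let
$$F=\sum_{s=1}^wx_s\widetilde M_s+\sum_{k=1}^{\varepsilon}z_k^e.\tag{11}$$
For $1\le i\le e-1$, the nonzero degree $i$ contractions of $F$ by monomials are:

* the $b_i(w)$ divisors of degree $i$ of the $\widetilde M_s$;
* the $b_{e-i}(w)$ sums $\sum_{s:\,D\mid\widetilde M_s}x_s\widetilde M_s/D$, one for each divisor $D$ of degree $e-i$;
* the $\varepsilon$ powers $z_k^i$.

They have disjoint supports, so $h_i=H^w_i$. ∎

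**Proof of Theorem 1.** By Proposition 8, Lemma 9 and symmetry, it remains to show that $w^*$ maximizes $\delta_i$ on $[0,W]$ for every $2\le i\le e/2$. We may assume $W\ge1$.

By (8), appending a monomial of degree $j$ changes $\delta_i$ by
$$\chi_i(j)=\begin{cases}-1&\text{if }2\le j\le i,\\ +1&\text{if }e-i+1\le j\le e-1,\\ 0&\text{otherwise.}\end{cases}$$
The reflection $j\mapsto e+1-j$ exchanges the first two ranges. Consider an interval $[a,t]\subset[0,e-1]$. If $a+t>e$ or $t=e-1$, the reflection of each of its points with $\chi_i=-1$ lies in $[a,t]$. If $a+t\le e$, the same is true of each point with $\chi_i=+1$. Thus
$$\sum_{j=a}^t\chi_i(j)\ge0\ \text{ if }a+t>e\text{ or }t=e-1,\qquad\sum_{j=a}^t\chi_i(j)\le0\ \text{ if }a+t\le e.\tag{12}$$

The list $M_1,M_2,\dots$ splits into consecutive blocks
$$B,\ By_1,\ \dots,\ By_1^{\,e-1-\deg B},\qquad y_1\nmid B.$$
Along a block, $\delta_i$ first weakly decreases and then weakly increases. By (12), its total change over a complete block is nonnegative.

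Let $a,t$ be the degrees attached to $M_W$ in the introduction. Exactly $W_0=W-(t-a+1)$ monomials precede the block of $M_W$. It follows that
$$\max_{0\le w\le W}\delta_i(w)=\max\{\delta_i(W_0),\delta_i(W)\},\qquad\delta_i(W)-\delta_i(W_0)=\sum_{j=a}^t\chi_i(j).\tag{13}$$
By (12), the maximum is attained at $w^*$ for every $i$. ∎

Note that (13) holds for any positive integer $W$.

**Proof of Corollary 3.** Here $W=\binom{m+e-2}{e-1}$, and $M_1,\dots,M_W$ are all the monomials of degree at most $e-1$ in $y_1,\dots,y_{m-1}$. Since $M_W$ ends a block, (12) and (13) show that $H^W$ is the least vector. Finally, $b_j(W)=\binom{m+j-1}j$. ∎

**Lemma 10.** *For $e=4$ we have $\max\{\delta_2(w):b_2(w)\le t\}=\Delta(t)$, and the maximum is attained with $b_2(w)=t$. In particular, $\Delta$ is nondecreasing.*

*Proof.* The case $t=0$ is clear. Let $t=\binom{m+1}2+k>0$ with $0\le k\le m$, and let $w$ be largest with $b_2(w)\le t$. Then $b_2(w)=t$, and $M_1,\dots,M_w$ consist of:

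* all monomials of degree at most $3$ in $y_1,\dots,y_{m-1}$;
* if $k\ge1$, the products of $y_m$ with the monomials of degree at most $2$ in $y_1,\dots,y_{k-1}$.

The last monomial has degree $3$ or degree at most $1$. By (12) and (13), the maximum is attained at $w$. The first group contributes $\binom{m+1}3-\binom m2=\binom m3$ to $\delta_2=\gamma_3-\gamma_2$. The second, if present, contributes $\binom k2-(k-1)=\binom{k-1}2$. ∎

**Proof of Theorem 2.** For $e=4,5$ over an infinite field, the possible values of $h_2$ form the whole interval $[f_{e,2}(r),\binom{r+1}2]$; see [Za] and [MZ, Theorem 2.5]. With Theorem 1, this proves (b). For (a), we must show that $h\ge f(r)$ if and only if $r-h\le\Delta(\lfloor h/2\rfloor)$.

If $h\ge H_2^w$ with $w$ admissible, then $h\ge2b_2(w)$. Lemma 10 gives $r-h\le\delta_2(w)\le\Delta(\lfloor h/2\rfloor)$.

Conversely, if $h\ge r$, then $h\ge H^0_2$. Suppose that $0<r-h\le\Delta(\lfloor h/2\rfloor)$. The function $\delta_2$ starts at $0$ and changes by at most $1$ at each step. By Lemma 10, some $w$ has $\delta_2(w)=r-h$ and $2b_2(w)\le h$. Then $w+b_1(w)=\delta_2(w)+2b_2(w)\le r$. So $w$ is admissible and $H^w_2=h$. ∎

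## 7. Flat bilinear forms and rigidity

Let $E$ be a real vector space with a nondegenerate inner product of signature $(p,q)$. Let $\beta\colon V\times V\to E$ be a flat symmetric bilinear form whose values span $E$. Write $\nu(\beta)=\dim\{x:\beta(x,V)=0\}$.

The "Main Lemma" of the theory states that $\nu(\beta)\ge\dim V-p-q$ when $\min(p,q)\le5$; see [dCD] and [DT, Chapter 4]. Dajczer and Florit [DF] showed that this fails in signature $(6,6)$. Since $\Delta(t)=0$ exactly when $t\le5$, the following theorem contains both facts.

**Theorem 11.** *In every signature,*
$$\nu(\beta)\ge\dim V-p-q-\Delta(\min(p,q)),$$
*and equality is attained for every $(p,q)$.*

*Proof.* We may assume $E\ne0$. By flatness, $\langle\beta(x,y),\beta(z,t)\rangle$ is symmetric in all four arguments. It defines a nonzero functional $\int$ on $\operatorname{Sym}^4V$, and hence a Gorenstein quotient $A$ of $\operatorname{Sym}V$ of socle degree $4$. We have $r=\dim A_1=\dim V-\nu(\beta)$, and $A_2\cong E$ isometrically.

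Let $X\subset A_1$ be a maximal subspace with $X^2=0$. Then $U=XA_1$ is totally isotropic, so $t=\dim U\le\min(p,q)$. Put $Z=\{z\in A_1:zX=0\}$. Then $X\subset Z$ and $A_1Z\subset U^\perp$.

Let $u$ be regular for the multiplication $A_1\times Z\to U^\perp/U$, and let $X'=\{z\in Z:uz\in U\}$, which contains $X$. Lemma 5 gives $A_1X'\subset uZ+U$. For $x\in X'$, $y\in A_1$ and $z\in Z$,
$$\int(uz)(xy)=\int(ux)(zy)=0 .$$
Also $A_1X'\subset U^\perp$. Thus $A_1X'$ is totally isotropic, so $X'^2=0$. By maximality $X'=X$, and therefore
$$\dim Z-\dim X\le p+q-2t.\tag{14}$$

If $X=0$, this says that $r\le p+q$. Otherwise, $A/(0:X)$ has $h$-vector $(1,\,r-\dim Z,\,t,\,\dim X)$. It is level, because $yA_1X=0$ implies $yX=0$ when $\deg y\le2$. Its trivial extension [St1, Example 4.3] is Gorenstein with $h$-vector $(1,r',2t,r',1)$, where $r'=r-\dim Z+\dim X$. By (14) and Theorem 2,
$$r-p-q\le r'-2t\le\Delta(t)\le\Delta(\min(p,q)).$$

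For sharpness, take $w$ with $b_2(w)=\min(p,q)$ and $\delta_2(w)=\Delta(\min(p,q))$. Use the real form (11) with $e=4$ and $\varepsilon=|p-q|$, giving its fourth powers the sign of $p-q$. The first sum contributes a space of dimension $2b_2(w)$ to $A_2$, in which the quadrics in the $y_j$ span a totally isotropic subspace of dimension $b_2(w)$. So $A_2$ has signature $(p,q)$, and the multiplication $A_1\times A_1\to A_2$ attains equality. ∎

Let $f\colon M^n\to\mathbb R^{n+p}$ be an isometric immersion with second fundamental form $\alpha$. Its *$s$-nullity* $\nu_s$ at a point is the largest value of $\nu(\pi_U\circ\alpha)$ over the $s$-dimensional normal subspaces $U$. For $p\le5$, the next result is the rigidity theorem of do Carmo and Dajczer [dCD], whose argument we follow.

**Corollary 12.** *Let $p$ be arbitrary and $M$ connected. Suppose that $\nu_s<n-2s-\Delta(s)$ at every point, for all $1\le s\le p$. Then every isometric immersion $\tilde f\colon M^n\to\mathbb R^{n+p}$ is congruent to $f$.*

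*Proof.* At a point, give the sum $N_f\oplus N_{\tilde f}$ of the normal spaces the difference of their metrics. The form $\beta=(\alpha,\tilde\alpha)$ is flat by the Gauss equations. Let $S$ be the span of its values, let $D=S\cap S^\perp$, and write $\dim D=p-s$.

The space $S/D$ is nondegenerate and lies in $D^\perp/D$, which has signature $(s,s)$. By Theorem 11, the induced form with values in $S/D$ has nullity at least $n-2s-\Delta(s)$. The isotropic space $D$ projects injectively to $N_f$. If $U$ is the orthogonal complement of its image, then $\dim U=s$ and $\nu(\pi_U\circ\alpha)\ge n-2s-\Delta(s)$. The hypothesis forces $s=0$.

Hence $S=D$ is the graph of an isometry $T\colon N_f\to N_{\tilde f}$ with $\tilde\alpha=T\alpha$. The values of $\alpha$ span $N_f$, so $T$ is a smooth bundle isometry.

Let $\mathcal K$ be the difference of the two normal connections, identified by $T$. By the Codazzi equations,
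$$\langle\mathcal K(X_1)\alpha(X_2,X_3),\alpha(X_4,X_5)\rangle$$
is symmetric in its first three arguments. It is also symmetric in the last two, so we may denote it by $\Theta_{45}$, and similarly for permutations of the five vectors. Since $\mathcal K(X)$ is skew-symmetric,
$$\Theta_{45}=-\Theta_{23}=\Theta_{14}=-\Theta_{25}=\Theta_{13}=-\Theta_{45}.$$
Thus $\mathcal K=0$, and the fundamental theorem of submanifolds gives the congruence. ∎
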